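\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\BS}{\mathbb{S}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\ul}{\underline}
\newcommand{\Rdet}{R{\det}_*}
\DeclareMathOperator{\Quot}{Quot}
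\DeclareMathOperator{\HQuot}{HQuot}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Quot schemes and the Borel--Weil--Bott theorem]{Quot schemes, tautological complexes and the Borel--Weil--Bott theorem in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a coherent sheaf on a smooth projective complex curve $C$. We compute the cohomology of Schur functors of tautological complexes on the Quot scheme of quotients of $V$. The genus of $C$ and the rank of the quotients are arbitrary, and the partitions vary in an explicit range which grows linearly with the degree. For $C=\PP^1$ this proves the three conjectures of Marian, Oprea and Sam in their full range, as well as a vanishing conjecture of Sinha and Zhang. We also extend the result to hyperquot schemes.
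\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notations}
Let $C$ be a smooth connected projective curve of genus $g$ over $\CC$. We write $D(C)$ for its bounded derived category and $\Pic$ for a connected component of its Picard scheme; the degree will be clear from the context. The slope of a nonzero coherent sheaf is $\mu=\deg/\rk$, so torsion sheaves have slope $+\infty$. We put $\chi(A,B)=\sum(-1)^i\dim\Ext^i(A,B)$. Tensor products and pull-backs are derived.

The Schur functor of a partition $\lambda$ is denoted by $\BS^\lambda$, so that $\BS^{(p)}=\Sym^p$ and $\BS^{(1^p)}=\Lambda^p$. For a perfect complex, $\BS^\lambda$ is the direct summand of the $|\lambda|$-th tensor power cut out by a Young idempotent.

\subsection{Quot schemes and tautological complexes}
Let $V$ be a coherent sheaf of rank $n$ on $C$. The scheme $\Quot=\Quot_d(V,r)$ parametrizes exact sequences
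$$
0\to S\to V\to Q\to 0,\qquad \rk Q=r,\quad \deg Q=d .
$$
We set $s=\rk S=n-r$. The determinant of $Q$ defines a map $\det\colon\Quot\to\Pic$.

We regard $\Quot$ as a derived scheme \cite{CFK}, and all cohomology is taken on this derived scheme. It coincides with the classical Quot scheme whenever the latter has the expected dimension $\chi(S,Q)$. This is so if $C=\PP^1$ and $V$ is trivial \cite{St}, if $V$ is locally free and $r=0$, and if $V$ is locally free and $d\gg0$ \cite{PR}. In these cases the theorems below are about ordinary sheaf cohomology.

Let $\CS$ and $\CQ$ be the universal subsheaf and quotient on $C\times\Quot$, and let $\pi$ be the projection to $\Quot$. An object $A\in D(C)$ defines two perfect complexes on $\Quot$:
$$
\CS_A=R\pi_*(\CS\otimes A),\qquad \CQ_A=R\pi_*(\CQ\otimes A).
$$
For a line bundle $L$, the complex $\CQ_L$ is usually denoted by $L^{[d]}$. For a point $x\in C$ we write $\CS_x$ instead of $\CS_{\CO_x}$; this is the restriction of $\CS$ to $\{x\}\times\Quot$.

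\subsection{The Borel--Weil--Bott theorem}
When $C=\PP^1$, $V$ is trivial and $d=0$, the Quot scheme is a Grassmannian, and the cohomology of Schur functors of these complexes is given by Bott's theorem. In general, assume that $s\geq1$ and put
$$
B_S=d+r\left(\left\lfloor\frac{d-\deg V}{s}\right\rfloor+1\right)-ng .
$$

\begin{Thm}\label{T:main}
Let $\lambda^1,\dots,\lambda^p$ and $\nu^1,\dots,\nu^q$ be nonempty partitions, and let $A_i,M_j\in D(C)$.
\begin{enumerate}
\item If $p\geq1$ and $\sum|\lambda^i|+\sum|\nu^j|\leq B_S$, then
$$
\Rdet\Big(\bigotimes_i\BS^{\lambda^i}\CS_{A_i}\otimes\bigotimes_j\BS^{\nu^j}\CQ_{M_j}\Big)=0 .
$$
\item If $q\geq0$ and $\sum|\nu^j|\leq B_S$, then the natural map
$$
\bigotimes_j\BS^{\nu^j}R\Gamma(C,V\otimes M_j)\otimes\CO_{\Pic}\longrightarrow\Rdet\Big(\bigotimes_j\BS^{\nu^j}\CQ_{M_j}\Big)
$$
is an isomorphism. In particular,
$$
H^\bullet\Big(\Quot,\bigotimes_j\BS^{\nu^j}\CQ_{M_j}\Big)=\bigotimes_j\BS^{\nu^j}H^\bullet(C,V\otimes M_j)\otimes\Lambda^\bullet H^1(C,\CO_C).
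$$
\item If $p\geq1$, $x_1,\dots,x_p\in C$ and $\sum\lambda^i_1\leq B_S$, then $\Rdet\big(\bigotimes_i\BS^{\lambda^i}\CS_{x_i}\big)=0$.
\end{enumerate}
\end{Thm}

Let us compare this with what was known. For $r=0$ the exterior powers of $L^{[d]}$ are completely understood. Their Euler characteristics were found in \cite{OS}, and their cohomology was computed in \cite{MN}, after partial results in \cite{MOS,Kr}. In this case Theorem~\ref{T:main} has a smaller range than \cite{MN}, but it applies to all Schur functors.

For $r>0$ the known results on these cohomology groups concern $C=\PP^1$. Take $V=\CO^n$. Marian, Oprea and Sam \cite[Conjectures 1.3.1, 1.3.2]{MOS} conjectured formulas for the Euler characteristics of $\Lambda^pL^{[d]}$ and $\Sym^pL^{[d]}$ in the range $p\leq d+r(\lfloor d/s\rfloor+1)$, which is exactly $p\leq B_S$. Gautam, Lin and Sinha \cite[Theorem 1.1]{GLS} proved the genus zero case of assertions (1) and (2) when the total size of the partitions is less than $n(d+1)/s$. (They also allow nontrivial $V$.) Their range agrees with the conjectured one when $s$ divides $d+1$, and is smaller in general. Their proof uses Str\o mme's embedding into a product of two Grassmannians, which is special to $\PP^1$.

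Sinha and Zhang \cite[Problem 1.11]{SZ} conjectured that on $\Quot_d(\CO_{\PP^1}^n,r)$ the bundle $\BS^\lambda\CS_x$ has no cohomology for $0<\lambda_1\leq d+r$. This was known for $|\lambda|<n(d+1)/s$ by \cite[Theorem 1.11]{GLS}, and assertion (3) proves it in general. They also asked whether $\Rdet\CO_{\Quot}=\CO_{\Pic}$ in any genus for $d\gg0$ \cite[Remark 1.4]{SZ}. The case $q=0$ of assertion (2) gives a positive answer.

The bound $B_S$ cannot be raised in general. Indeed, let $s=1$, let $V$ be locally free, and let $d\gg0$. Then $\det$ is a projective bundle of relative dimension $B_S$, and $\CS_x$ restricts to $\CO(-1)$ on its fibres.

\subsection{Dual tautological complexes}
Assume now that $r\geq1$, and put
$$
B_Q=d-\deg V+s\left(\left\lfloor\frac dr\right\rfloor+1\right)-ng .
$$

\begin{Thm}\label{T:dual}
Let $q\geq1$, let $\nu^1,\dots,\nu^q$ be nonempty partitions, and let $M_1,\dots,M_q$ be vector bundles on $C$. Assume that
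$$
\sum_j|\nu^j|\leq B_Q,\qquad \sum_j\nu^j_1\cdot\rk M_j<s .
$$
Then $\Rdet\big(\bigotimes_j(\BS^{\nu^j}\CQ_{M_j})^\vee\big)=0$.
\end{Thm}

For $C=\PP^1$, $V=\CO^n$, exterior powers and line bundles $M_j$, these are exactly the hypotheses of the third conjecture of \cite{MOS} (Conjecture 1.3.3), which predicts that the Euler characteristic vanishes. Thus that conjecture holds, and it holds for every cohomology group. Partial results were obtained in \cite[Theorems 1.8, 1.10]{GLS}, where the line bundles have large degrees differing by at most one.

\subsection{The case of flags}
Fix ranks $0<s_1<\dots<s_l<n$. The hyperquot scheme $\HQuot$ parametrizes flags of subsheaves $S_1\subset\dots\subset S_l\subset V$ with $\rk S_i=s_i$ and with fixed degrees. We record the degrees by the numbers
$$
\delta_i=s_i\,\mu(V)-\deg S_i .
$$
Again we use the natural derived structure, recalled in Section~\ref{S:flags}. For $C=\PP^1$ and $V=\CO^n$ the hyperquot scheme is smooth of the expected dimension (see e.g.\ \cite{MR}), and for $s_i=i$ it is Laumon's space of quasiflags. The sheaves $S_i$ and $V/S_i$ give complexes $\CS_{i,A}$ and $\CQ_{i,A}$, and their determinants give a map $\det\colon\HQuot\to\Pic^{\times l}$.

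\begin{Thm}\label{T:flags}
Let $N\geq0$, and assume that $\delta_i\geq(g+N/2)\,s_i(n-s_i)$ for all $i$. Let $G$ be a tensor product of Schur functors of complexes of the form $\CS_{i,A}$ and $\CQ_{i,M}$, whose partitions are nonempty and have total size at most $N$.
\begin{enumerate}
\item If some factor is of the form $\BS^\lambda\CS_{i,A}$, then $\Rdet G=0$.
\item If $G=\bigotimes_j\BS^{\nu^j}\CQ_{i_j,M_j}$, then $\Rdet G=\bigotimes_j\BS^{\nu^j}R\Gamma(C,V\otimes M_j)\otimes\CO_{\Pic^{\times l}}$.
\end{enumerate}
\end{Thm}

Vanishing results of this kind for flags were anticipated in genus zero in \cite[Remark 1.7]{SZ}.

\subsection{The method}
The Quot scheme is the last member of a chain of moduli stacks of pairs which depend on a parameter $\tau$. Such chains go back to \cite{Th} and \cite{BDW}; see \cite{GI} for a recent study of the birational geometry of $\Quot$ by their means. We show that the cohomology does not change along the chain, and at its other end we compute it by looking at the action of scalars.

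To cross a wall we estimate the weights of the local cohomology along the unstable strata. This technique is due to Teleman \cite{Te}. It was extended to derived stacks by Halpern-Leistner \cite{HL}, and applied to Euler characteristics on moduli of gauged maps in \cite{HLH}. We prove the version that we need directly, with the help of a Koszul complex. To pass to flags we forget one member of the flag at a time. These projections were used in \cite[\S4]{BFS} to prove a vanishing theorem on Laumon spaces of large degree.

\subsection{Organization of the paper}
Section~\ref{S:pairs} sets up the stacks of pairs. In Section~\ref{S:van} we prove two vanishing criteria for local cohomology, and in Section~\ref{S:walls} we apply them to all the walls. Theorems~\ref{T:main} and~\ref{T:dual} are deduced in Section~\ref{S:quot}, and Theorem~\ref{T:flags} in Section~\ref{S:flags}.

\section{Stacks of pairs}\label{S:pairs}

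\subsection{Two abelian categories}
One argument will serve for both Theorem~\ref{T:main} and Theorem~\ref{T:dual}. Let $\CA$ be the category $\Coh(C)$ (\emph{case} Q) or its opposite category (\emph{case} S). For $E\in\CA$ we denote the underlying sheaf by $\ul E$. We set $\rk E=\rk\ul E$. We set $\deg E=\deg\ul E$ in case Q, and $\deg E=-\deg\ul E$ in case S. The \emph{type} of $E$ is $(\rk E,\deg E)$, and its slope is $\deg E/\rk E$. Thus nonzero torsion objects have slope $+\infty$ in case Q and $-\infty$ in case S.

In Sections~\ref{S:pairs}--\ref{S:walls}, morphisms, subobjects, quotients and slopes of objects are understood in $\CA$, unless we speak of sheaves. In both cases Harder--Narasimhan filtrations exist, $\Ext^i$ vanishes for $i>1$, and
\begin{equation}\label{E:RR}
\chi(A,B)=\rk A\cdot\deg B-\rk B\cdot\deg A+\rk A\cdot\rk B\cdot(1-g).
\end{equation}
A semistable object of finite slope is a vector bundle.

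We write $E\leq\tau$ if all nonzero subobjects of $E$ have slope $\leq\tau$, and $E\geq\tau$ if all nonzero quotients of $E$ have slope $\geq\tau$. Strict inequalities have a similar meaning. The zero object satisfies all these conditions.

The stack $\Coh_\kappa$ of objects of type $\kappa$ is smooth. Let $\Coh^m_\kappa\subset\Coh_\kappa$ be given by the condition that all nonzero quotient sheaves of $\ul E$ have slope $\geq m$. This is an open substack of finite type, and the condition is closed under extensions. Let $\Coh^{ss}_\kappa$ be the open substack of semistable objects. The determinant of $\ul E$ defines a map $\det\colon\Coh_\kappa\to\Pic$.

\subsection{Pairs}
Let $W\in\CA$ be the object with $\ul W=V$, and let $(n,w)$ be its type. A \emph{pair} of type $(k,e)$ is an object $E$ of type $(k,e)$ with a morphism $\varphi\colon W\to E$. The pairs with $\varphi$ an epimorphism form the Quot scheme. Here $\ul E=Q$ in case Q, and $\ul E=S$ in case S.

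Let $\tau\in\QQ$; in case Q we also allow $\tau=\infty$. We define three stacks of pairs of type $(k,e)$:
\begin{align*}
\fM_\tau&:\quad E\leq\tau,\quad \coker\varphi\geq\tau;\\
\fM^+_\tau&:\quad E\leq\tau,\quad \coker\varphi>\tau;\\
\fM^-_\tau&:\quad E<\tau,\quad \coker\varphi\geq\tau.
\end{align*}
For $k\geq1$ let $\CT\subset\QQ$ be the discrete set of fractions with denominator at most $k$.

\begin{Lem}\label{L:chain}
\begin{enumerate}
\item These stacks are open in the stack of all pairs, and of finite type.
\item If $\tau<\tau'$ are consecutive elements of $\CT$, then $\fM^+_\tau=\fM^-_{\tau'}$.
\item For finite $\tau\gg0$, the stack $\fM^+_\tau$ equals $\Quot$ in case {\rm S}, and equals $\fM^-_\infty$ in case {\rm Q}. In case {\rm Q} we have $\fM^+_\infty=\Quot$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) In case S the condition $E\leq\tau$ says that $E\in\Coh^{-\tau}$. In case Q the sheaf $\ul E$ is an extension of $\coker\varphi$ by a quotient of $V$, so the slopes of its quotients are bounded below. This gives boundedness.

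The conditions on $E$ are well known to be open. For $\tau=\infty$ the conditions on $\coker\varphi$ say that it is torsion, resp.\ zero, and they are open too. For finite $\tau$ the condition on $\coker\varphi$ fails if and only if $E$ has a nonzero quotient of slope $<\tau$, resp.\ $\leq\tau$, on which $\varphi$ vanishes. In a bounded family such quotients have finitely many types. So this locus is closed, by the properness of relative Quot schemes.

(2) All finite slopes of subquotients of $E$ belong to $\CT$.

(3) The degrees of the quotients of $W$ are bounded below by a constant $-c$. Hence $\deg\coker\varphi\leq e+c$. If $\tau>\max(0,e+c)$ and $\coker\varphi\geq\tau$, then $\coker\varphi$ has rank zero, and in case S it is zero. Conversely, the pairs with torsion cokernel in case Q, and those with zero cokernel in case S, form a bounded family. So the finite slopes of the subobjects of their $E$ are bounded above. The last assertion is clear.
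\end{proof}

\subsection{The Koszul model}\label{SS:koszul}
Fix $m\ll0$. Choose an exact sequence of sheaves
$$
0\to V_1\to V_0\to V\to0,
$$
where $V_0$ is a direct sum of line bundles of degree less than $m-2g$. For $E\in\Coh^m$ we have $\Ext^1(V_i,\ul E)=0$ and $\Hom(\ul E,V_i)=0$. We put
\begin{align*}
P^0(E)&=\Hom(V_0,\ul E), & P^1(E)&=\Hom(V_1,\ul E) &&\text{in case Q},\\
P^0(E)&=\Ext^1(\ul E,V_1), & P^1(E)&=\Ext^1(\ul E,V_0) &&\text{in case S}.
\end{align*}
In both cases $P^0$ and $P^1$ are vector bundles on $\Coh^m$. They are covariant and exact in $E\in\CA$, and functorially in families
\begin{equation}\label{E:two-term}
\RHom(W,E)=[P^0(E)\to P^1(E)].
\end{equation}

Let $\fX$ be the total space of $P^0$ over $\Coh^m_{k,e}$. It is a smooth stack, and we write its points as $(E,\xi)$. The differential of \eqref{E:two-term} defines a section $\sigma$ of $P^1$ over $\fX$. Its zero locus $\fM$ is the stack of pairs with $E\in\Coh^m$. Let $\Kos=(\Lambda^\bullet(P^1)^\vee,\sigma)$ be the Koszul complex of $\sigma$; it is acyclic outside $\fM$.

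The derived zero locus of $\sigma$ is the derived stack of pairs, that is, the relative spectrum of $\Sym\RHom(W,E)^\vee$. It does not depend on the resolution, and its open part $\Quot$ is the derived Quot scheme. Only finitely many types and values of $\tau$ will occur in any argument, and we take $m$ small enough for all of them.

Let $\fU\subset\fM$ be open, and let $G$ be a perfect complex on $\Coh_{k,e}$. Choose an open $\widetilde\fU\subset\fX$ with $\widetilde\fU\cap\fM=\fU$, and put
$$
\CH(\fU,G)=\Rdet\big((G\otimes\Kos)|_{\widetilde\fU}\big).
$$
This complex on $\Pic$ does not depend on $\widetilde\fU$. For a closed subset $Z\subset\fU$ there is a version with supports, and an exact triangle
\begin{equation}\label{E:triangle}
\CH_Z(\fU,G)\to\CH(\fU,G)\to\CH(\fU\setminus Z,G).
\end{equation}
All our stacks are quotient stacks of finite type over $\CC$, so direct images commute with filtered colimits.

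\subsection{Insertions}
For $A\in D(C)$ we put $T_A(E)=R\Gamma(C,\ul E\otimes A)$ in case S, and $T_A(E)=R\Gamma(C,\ul E\otimes A)^\vee$ in case Q. In both cases $T_A$ is contravariant and exact in $E\in\CA$. On $\Quot$ it restricts to $\CS_A$, resp.\ $\CQ_A^\vee$. An \emph{insertion} is a complex on $\Coh$ of the form
$$
G(E)=\bigotimes_i\BS^{\lambda^i}T_{A_i}(E),
$$
where the $\lambda^i$ are nonempty. The empty product $G=\CO$ is called the \emph{trivial} insertion.

We attach to $G$ two integers $a(G)=\sum a_i$ and $b(G)=\sum b_i$, where
$$
a_i=\begin{cases}\lambda^i_1&\text{if }A_i=\CO_x,\ x\in C,\\ |\lambda^i|&\text{otherwise,}\end{cases}
\qquad
b_i=\begin{cases}\lambda^i_1\rk A_i&\text{if $A_i$ is a vector bundle,}\\ |\lambda^i|&\text{otherwise.}\end{cases}
$$

Suppose that, in a family, $E$ is an extension of two objects $K$ and $E'$, in either order. Then $G(E)$ is an iterated extension of complexes $G_u(K,E')$, $u\geq0$. Here $G_u$ is a direct sum of terms
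$$
\bigotimes_i\BS^{\alpha^i}T_{A_i}(K)\otimes\BS^{\beta^i}T_{A_i}(E'),\qquad \alpha^i\subset\lambda^i,\quad\sum|\alpha^i|=u,
$$
and $G_0(K,E')=G(E')$.

\begin{Lem}\label{L:width}
If $K$ is a vector bundle of rank $j\geq1$, then $G_u(K,E')=0$ for $u>a(G)j$. If $K$ is a torsion sheaf of length $\ell\geq1$, then $G_u(K,E')=0$ for $u>b(G)\ell$.
\end{Lem}

\begin{proof}
We always have $|\alpha^i|\leq|\lambda^i|$. If $T_{A_i}(K)$ is a vector bundle of rank $t$ placed in degree zero, then a nonzero term has at most $t$ rows in $\alpha^i$, so $|\alpha^i|\leq\lambda^i_1t$. This applies with $t=j$ when $K$ is a vector bundle and $A_i=\CO_x$. It applies with $t=\ell\rk A_i$ when $K$ is torsion and $A_i$ is a vector bundle.
\end{proof}

\section{Vanishing}\label{S:van}

\subsection{The strata}
Fix a type $(k,e)$ with $k\geq1$, and a value of $\tau$. Consider a pair in $\fM_\tau$. Let $K^+$ be the last Harder--Narasimhan quotient of $\coker\varphi$ if it has slope $\tau$, and zero otherwise. Let $K^-$ be the first Harder--Narasimhan subobject of $E$ if it has slope $\tau$, and zero otherwise. Then $\fM^\pm_\tau$ is the locus $K^\pm=0$.

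A nonzero object of slope $\tau$ has type $\kappa=(j,\delta)$. Here $j\geq1$ and $\delta=j\tau$ if $\tau$ is finite, while $j=0$ and $\delta\geq1$ if $\tau=\infty$. We order these types by their \emph{size}, which is $j$ in the first case and $\delta$ in the second. Let $Z^\pm_\kappa\subset\fM_\tau$ be the locus where $K^\pm$ has type $\kappa$. Let $\fU^\pm_\kappa\subset\fM_\tau$ be the locus where the size of $K^\pm$ does not exceed the size of $\kappa$. Only finitely many $Z^\pm_\kappa$ are nonempty.

A prime will mark the stacks and complexes attached to the type $(k',e')=(k-j,e-\delta)$. We introduce two stacks:
\begin{align*}
\fF^+&=\{0\to E'\to E\to K\to0,\ \ \xi\in P^0(E')\},\\
\fF^-&=\{0\to K\to E\to E'\to0,\ \ \xi\in P^0(E)\},
\end{align*}
where $K\in\Coh^m_\kappa$ and $E'\in\Coh^m_{k',e'}$. Each of them has two maps
$$
\fX\overset{f}{\longleftarrow}\fF^\pm\overset{\rho}{\longrightarrow}\Coh^m_\kappa\times\fX' .
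$$
The map $f$ remembers $(E,\xi)$. The map $\rho$ remembers $K$, $E'$ and the induced element of $P^0(E')$.

For $\fF^+$, the map $\rho$ is the vector bundle stack of the complex $\RHom(K,E')[1]$. For $\fF^-$, it is a $P^0(K)$-torsor over the vector bundle stack of $\RHom(E',K)[1]$. In particular, $\fF^\pm$ is smooth.

Choose $m_0$ so that $\fM_\tau$ lies over $\Coh^{m_0}$. The subobjects and quotients of types $\kappa$ and $(k',e')$ of the objects of $\Coh^{m_0}_{k,e}$ form a bounded family, and we may assume that they lie in $\Coh^m$. Then $f$ is proper over $\Coh^{m_0}$. Indeed, there $\fF^-$ is a relative Quot scheme of the universal sheaf. Similarly, $\fF^+$ is the closed subscheme of a relative Quot scheme where the image of $\xi$ in $P^0(K)$ vanishes.

Finally, choose an open $\fY\subset\fX'$ with $\fY\cap\fM'=\fM'^{\,\pm}_\tau$, and put
$$
\fB=\Coh^{ss}_\kappa\times\fY,\qquad \fS=\rho^{-1}(\fB)\subset\fF^\pm .
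$$

\begin{Lem}\label{L:strata}
\begin{enumerate}
\item The locus $\fU^\pm_\kappa$ is open in $\fM_\tau$, and $Z^\pm_\kappa$ is closed in it.
\item There is an open $\widetilde\fU\subset\fX$ with $\widetilde\fU\cap\fM=\fU^\pm_\kappa$ over which $f$ is a closed embedding. Its image meets $\fM$ in $Z^\pm_\kappa$.
\item The open substacks $f^{-1}(\widetilde\fU)$ and $\fS$ have the same intersection with $f^{-1}(\fM)$.
\item The normal bundle of $f$ over $\widetilde\fU$ is the restriction of a perfect complex $\CN^\pm$ on $\fF^\pm$. The complex $\CN^+$ is an extension of $\RHom(E',K)[1]$ and $P^0(K)$, and $\CN^-=\RHom(K,E')[1]$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $(E,\varphi)\in\fM_\tau$. The fibre of $\fF^+$ over this point is the scheme of quotients of $\coker\varphi$ of type $\kappa$. Since $\coker\varphi\geq\tau$, each of them is semistable, and is a quotient of $K^+$. The fibre of $\fF^-$ is the scheme of subobjects of $E$ of type $\kappa$. Since $E\leq\tau$, each of them is semistable, and is contained in $K^-$.

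So the fibre is empty if $K^\pm$ has smaller size than $\kappa$, and it is the single point $K=K^\pm$ if the sizes are equal. It follows that the locus where $K^\pm$ has size at least $t$ is the union of the images of $f$ over all $\kappa$ of size at least $t$. This locus is closed, which proves (1).

Let $\varphi'\colon W\to E'$ be the induced morphism. The tangent space to the fibre at $K=K^+$ is $\Hom(\coker\varphi',K)$, and it vanishes since $\coker\varphi'>\tau$. The tangent space at $K=K^-$ is $\Hom(K,E')$, and it vanishes since $E'<\tau$. A proper morphism is a closed embedding over a neighbourhood of any point whose fibre is empty or a single reduced point. This proves (2).

For (3), consider a point of $f^{-1}(\fM)$. It determines pairs $(E,\varphi)$ and $(E',\varphi')$; for $\fF^+$ we use here that $P^1(E')\to P^1(E)$ is injective. We must show that $(E,\varphi)\in\fU^\pm_\kappa$ if and only if $K$ is semistable and $(E',\varphi')\in\fM'^{\,\pm}_\tau$. For $\fF^+$, the object $\coker\varphi$ is an extension of $K$ by $\coker\varphi'$. For $\fF^-$, it is an extension of $\coker\varphi'$ by a quotient of $K$. The conditions $\leq\tau$ and $\geq\tau$ are closed under extensions, so the ``if'' part follows. If $(E,\varphi)\in\fU^\pm_\kappa$, then $K=K^\pm$, and the ``only if'' part follows from the definition of $K^\pm$.

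For (4), let $\CN^\pm$ be the cone of the differential of $f$. The stack of exact sequences $0\to E_1\to E\to E_2\to0$ has relative tangent complex $\RHom(E_1,E_2)$ over $\Coh$. For $\fF^+$ there is in addition the contribution $P^0(E)/P^0(E')=P^0(K)$.
\end{proof}

\subsection{Weights}
The group $\mathbb G_m$ acts on each point of $\fB$ by scalar automorphisms of $K$. Hence every quasicoherent complex on $\fB$ is a direct sum of its weight components. We normalize the weights so that $P^i(K)$ has weight $1$. Then $G_u(K,E')$ has weight $-u$. A complex of nonzero weight has zero direct image under any map from $\fB$ to a scheme. Note that $\det\circ f$ factors through $\rho$.

The direct image of $\CO$ from the vector bundle stack of a complex $\mathcal V$ is $\Sym\mathcal V^\vee$. For a torsor under a vector bundle $\mathcal V$, it has a filtration with this associated graded. The description of $\rho$ therefore shows that
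\begin{equation}\label{E:rho}
R\rho_*\CO_\fS\text{ has weights }\geq0\text{ for }\fF^+\text{ and }\leq0\text{ for }\fF^-,
\end{equation}
and that its component of weight zero is $\CO_\fB$.

\subsection{Local cohomology}
Let $\iota\colon Y\hookrightarrow X$ be a closed embedding of smooth stacks, with ideal $I$ and normal bundle $N$ of rank $c$. The local cohomology of a perfect complex $F$ along $Y$ is the colimit of the complexes $R\mathcal{H}om(\CO/I^h,F)$. The successive cones are
$$
\iota_*(\iota^*F\otimes\det N\otimes\Sym^hN)[-c],\qquad h\geq0 .
$$

We apply this to the embedding of Lemma~\ref{L:strata}(2) and to $F=G\otimes\Kos$. The complex $f^*\Kos$ is acyclic outside $f^{-1}(\fM)$. By Lemma~\ref{L:strata}(3), we may thus compute the direct images on $\fS$ instead of $f^{-1}(\widetilde\fU)$. We conclude that $\CH_{Z^\pm_\kappa}(\fU^\pm_\kappa,G)$ has an exhaustive increasing filtration whose graded pieces are shifts of
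\begin{equation}\label{E:pieces}
\Rdet\Big(\big(f^*(G\otimes\Kos)\otimes\det\CN^\pm\otimes\Sym^h\CN^\pm\big)\big|_\fS\Big),\qquad h\geq0 .
\end{equation}

Each factor in \eqref{E:pieces} is a finite iterated extension of complexes pulled back from $\fB$. Their weights are as follows.
\begin{itemize}
\item For $f^*G$ they are the numbers $-u$ such that $G_u\neq0$ on $\fB$.
\item For $f^*\Kos$ the pieces are shifts of $\Lambda^{i}P^1(K)^\vee\otimes\Lambda^{i'}P^1(E')^\vee$. So the weights lie between $-\rk P^1(K)$ and $0$.
\item By Lemma~\ref{L:strata}(4), the complex $\CN^\pm$ has weight $\pm1$. So $\det\CN^\pm\otimes\Sym^h\CN^\pm$ has weight $\pm(\rk\CN^\pm+h)$.
\end{itemize}
We put
$$
\eta^+_\kappa=\chi(W,K)-\chi(E',K),\qquad \eta^-_\kappa=-\chi(K,E').
$$
By Lemma~\ref{L:strata}(4) and \eqref{E:two-term}, we have $\rk\CN^+=\eta^+_\kappa+\rk P^1(K)$ and $\rk\CN^-=\eta^-_\kappa$.

\begin{Prop}\label{P:plus}
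Let $G$ be an insertion such that $G_u=0$ on $\fB$ for all $u\geq\eta^+_\kappa$. Then $\CH_{Z^+_\kappa}(\fU^+_\kappa,G)=0$.
\end{Prop}

\begin{proof}
Push the complex in \eqref{E:pieces} forward to $\fB$. By the projection formula and \eqref{E:rho}, each weight of the result is at least
$$
-u-\rk P^1(K)+\rk\CN^+=\eta^+_\kappa-u
$$
for some $u$ with $G_u\neq0$. This number is positive, so \eqref{E:pieces} vanishes for all $h$.
\end{proof}

\begin{Prop}\label{P:minus}
Let $G$ be any insertion.
\begin{enumerate}
\item If $\eta^-_\kappa>0$, then $\CH_{Z^-_\kappa}(\fU^-_\kappa,G)=0$.
\item If $\eta^-_\kappa=0$, then the pull-back along $\rho$ induces an isomorphism
$$
\Rdet\big((G(E')\otimes\Kos')|_\fB\big)\overset{\sim}{\longrightarrow}\CH_{Z^-_\kappa}(\fU^-_\kappa,G).
$$
\end{enumerate}
\end{Prop}

\begin{proof}
The direct image on $\fB$ of the complex in \eqref{E:pieces} has weights at most $-\eta^-_\kappa-h$. This proves (1).

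In (2) the normal bundle is zero, so $\CH_{Z^-_\kappa}(\fU^-_\kappa,G)$ is the direct image of $f^*(G\otimes\Kos)|_\fS$. The epimorphism $E\to E'$ gives morphisms $\rho^*G(E')\to f^*G$ and $\rho^*\Kos'\to f^*\Kos$. Their cones are iterated extensions of pull-backs of complexes of negative weight. The cone of $\CO_\fB\to R\rho_*\CO_\fS$ has negative weights as well. Hence the component of weight zero of $R\rho_*f^*(G\otimes\Kos)$ is $G(E')\otimes\Kos'$.
\end{proof}

\section{Wall-crossing}\label{S:walls}

\subsection{The numerical data}
Let $1\leq k\leq n$. We put
$$
B(k,e)=e-w+(n-k)\left(\left\lfloor\frac ek\right\rfloor+1\right)-ng .
$$
We also put $\tau_0=e/k$ if $g\geq1$, and $\tau_0=\lceil e/k\rceil$ if $g=0$. The stack $\fM^-_{\tau_0}$ is empty, since the finite Harder--Narasimhan slopes on $\PP^1$ are integers.

Let $\tau$ be finite and $\kappa=(j,j\tau)$. Formula \eqref{E:RR} gives
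\begin{align}
\eta^+_\kappa&=j\big((n-k)\tau+e-w+(n-k+j)(1-g)\big),\label{E:etaplus}\\
\eta^-_\kappa&=j(k'\tau-e')+jk'(g-1).\label{E:etaminus}
\end{align}
For $\tau=\infty$ and $\kappa=(0,\delta)$ it gives
\begin{equation}\label{E:etainfty}
\eta^+_\kappa=(n-k)\delta,\qquad \eta^-_\kappa=k\delta .
\end{equation}

\begin{Prop}\label{P:cross}
Let $G$ be an insertion.
\begin{enumerate}
\item For $\tau>\tau_0$, finite or not, the restriction $\CH(\fM_\tau,G)\to\CH(\fM^-_\tau,G)$ is an isomorphism.
\item The restriction $\CH(\fM_\tau,G)\to\CH(\fM^+_\tau,G)$ is an isomorphism if $\tau_0\leq\tau<\infty$ and $a(G)\leq B(k,e)$. It is also an isomorphism if $\tau=\infty$ and $b(G)<n-k$.
\end{enumerate}
\end{Prop}

\begin{proof}
We remove the strata one at a time, starting with the largest size. By \eqref{E:triangle}, it is enough to show that the local cohomology along each nonempty stratum vanishes.

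(1) By Proposition~\ref{P:minus}(1), we need $\eta^-_\kappa>0$. For $\tau=\infty$ this follows from \eqref{E:etainfty}. Let $\tau$ be finite. Since $\tau>e/k$, we have $E'\neq0$. Since $E'<\tau$, we get $e'<k'\tau$; this also holds when $E'$ is torsion, which can happen only in case S. If $g\geq1$, then \eqref{E:etaminus} is positive.

If $g=0$, then $\tau$ is an integer and $E'\leq\tau-1$. Hence $\eta^-_\kappa=j\big(k'(\tau-1)-e'\big)\geq0$. Equality would give $e=j\tau+k'(\tau-1)$, and so $\tau=\lceil e/k\rceil=\tau_0$, which is excluded.

(2) Let $\tau$ be finite. We have $\tau\geq\lfloor e/k\rfloor$ and $1\leq j\leq k$. So \eqref{E:etaplus} gives
$$
\eta^+_\kappa\geq j\big(B(k,e)+1\big)>a(G)j .
$$
For $\tau=\infty$, formula \eqref{E:etainfty} gives $\eta^+_\kappa>b(G)\delta$. In both cases Lemma~\ref{L:width} shows that Proposition~\ref{P:plus} applies.
\end{proof}

\subsection{The first wall}
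It remains to compute $\CH(\fM_{\tau_0},G)$. We first treat the case $\tau_0=e/k$, which includes all curves of positive genus.

\begin{Lem}\label{L:first}
Assume that $\tau_0=e/k$. Then $\CH(\fM_{\tau_0},G)=0$ for every nontrivial insertion $G$, and the natural map $\CO_{\Pic}\to\CH(\fM_{\tau_0},\CO)$ is an isomorphism.
\end{Lem}

\begin{proof}
The stack $\fM_{\tau_0}$ consists of all pairs with $E$ semistable. It is a single stratum $Z^-_\kappa$ with $\kappa=(k,e)$ and $E'=0$. We apply Proposition~\ref{P:minus}(2). For nontrivial $G$ we have $G(0)=0$, which gives the first assertion. For $G=\CO$ we find that the pull-back
\begin{equation}\label{E:bun}
\Rdet\CO_{\Coh^{ss}_{k,e}}\to\CH(\fM_{\tau_0},\CO)
\end{equation}
is an isomorphism.

It remains to show that the source of \eqref{E:bun} is $\CO_{\Pic}$. For $g=0$ the stack $\Coh^{ss}_{k,e}$ is the classifying stack of $GL(k)$, and this is clear. Let $g\geq1$. The assertion does not involve $V$, and is unchanged when the bundles are tensored by a line bundle. So we may assume that we are in case S, that $V=\CO_C^k$, and that $e\geq\max(kg,2g-1)$. Then $B(k,e)=e-kg\geq0$. By \eqref{E:bun}, Proposition~\ref{P:cross} and Lemma~\ref{L:chain}, it is enough to show that $\Rdet\CO_X=\CO_{\Pic}$ for $X=\Quot_e(\CO_C^k,0)$.

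The variety $X$ is smooth, projective and irreducible, and it maps to $\Sym^eC$. Consider its open subset where $Q$ is generated by the first summand of $\CO_C^k$. This is the total space of a vector bundle over $\Sym^eC$, with fibre $H^0(\CO_D)^{k-1}$ at a divisor $D$. Thus $X$ is birational over $\Sym^eC$ to a projective bundle. Passing to a common resolution, we see that the derived direct image of $\CO_X$ on $\Sym^eC$ is $\CO_{\Sym^eC}$. Finally, $\Sym^eC\to\Pic$ is a projective bundle.
\end{proof}

\begin{Lem}\label{L:zero}
Assume that $g=0$ and that $k$ does not divide $e$. Put $k'=k\tau_0-e$ and $e'=k'(\tau_0-1)$. Then $1\leq k'<k$ and $B(k',e')=B(k,e)$. For every insertion $G$ we have
$$
\CH(\fM_{\tau_0},G)\simeq\CH(\fM'^{\,+}_{\tau_0-1},G),
$$
where $\fM'$ refers to pairs of type $(k',e')$.
\end{Lem}

\begin{proof}
Both $B(k,e)$ and $B(k',e')$ are equal to $n\tau_0-k'-w$. Put $j_0=k-k'$. For $\kappa=(j,j\tau_0)$, formula \eqref{E:etaminus} gives $\eta^-_\kappa=j(j-j_0)$. This is the rank of a normal bundle, so $Z^-_\kappa$ is empty for $j<j_0$. By Proposition~\ref{P:minus}(1), the strata with $j>j_0$ do not contribute.

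Since $\fM^-_{\tau_0}$ is empty, only the stratum with $j=j_0$ remains. For this stratum $\Coh^{ss}_\kappa$ is the classifying stack of $GL(j_0)$, so Proposition~\ref{P:minus}(2) gives $\CH(\fM_{\tau_0},G)\simeq\CH(\fM'^{\,-}_{\tau_0},G)$. Finally, $\fM'^{\,-}_{\tau_0}=\fM'^{\,+}_{\tau_0-1}$, because the finite Harder--Narasimhan slopes on $\PP^1$ are integers.
\end{proof}

\begin{Thm}\label{T:vanishing}
Let $1\leq k\leq n$, and let $G$ be an insertion with $a(G)\leq B(k,e)$. In case {\rm Q} assume also that $b(G)<n-k$. If $G$ is nontrivial, then $\CH(\Quot,G)=0$. If $G=\CO$, then the natural map $\CO_{\Pic}\to\CH(\Quot,\CO)$ is an isomorphism.
\end{Thm}

\begin{proof}
By Lemma~\ref{L:chain} and Proposition~\ref{P:cross}, the complexes $\CH(\Quot,G)$ and $\CH(\fM_{\tau_0},G)$ are connected by a finite chain of restriction maps, all of which are isomorphisms. If $\tau_0=e/k$, we conclude by Lemma~\ref{L:first}.

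Otherwise Lemma~\ref{L:zero} reduces us to $\fM'^{\,+}_{\tau_0-1}$, where $\tau_0-1=e'/k'$ and $a(G)\leq B(k',e')$. Now we apply Proposition~\ref{P:cross}(2) and Lemma~\ref{L:first} to the type $(k',e')$. For $G=\CO$ all the maps used are pull-backs, so they are compatible with the maps from $\CO_{\Pic}$.
\end{proof}

\section{Cohomology of Quot schemes}\label{S:quot}

\subsection{Proof of Theorem~\ref{T:main}}\label{SS:proof}
We work in case S, with $k=s$, $w=-\deg V$ and $e=d-\deg V$. Then $B(k,e)=B_S$ and $T_A=\CS_A$. The maps $\det S$ and $\det Q$ differ by an isomorphism between components of the Picard scheme. So Theorem~\ref{T:vanishing} gives assertion (3). It also gives assertions (1) and (2) for $q=0$.

In general, we first assume that all the partitions consist of one box. For $M\in D(C)$ there is an exact triangle
$$
\CS_M\to R\Gamma(C,V\otimes M)\otimes\CO_{\Quot}\to\CQ_M .
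$$
Consider the natural map
$$
\bigotimes_i\CS_{A_i}\otimes\bigotimes_jR\Gamma(C,V\otimes M_j)\longrightarrow\bigotimes_i\CS_{A_i}\otimes\bigotimes_j\CQ_{M_j}.
$$
Its cone is an iterated extension of shifts of products of constant complexes and of complexes of the form $\CS_A$. Each product has at least one and at most $p+q\leq B_S$ factors of the latter form. Hence $\Rdet$ kills the cone, and (1) and (2) follow from the case $q=0$.

The map above commutes with permutations of equal factors. Applying Young idempotents, we obtain (1) and (2) for arbitrary partitions. \qed

\subsection{Proof of Theorem~\ref{T:dual}}
We work in case Q, with $k=r$, $w=\deg V$ and $e=d$. Then $B(k,e)=B_Q$ and $T_M=\CQ_M^\vee$. The insertion $G=\bigotimes_j\BS^{\nu^j}T_{M_j}$ is nontrivial. It satisfies $a(G)=\sum|\nu^j|$ and $b(G)=\sum\nu^j_1\rk M_j$, so Theorem~\ref{T:vanishing} applies. \qed

\subsection{Two complements}
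The first one involves only the classical Quot scheme, whatever its dimension.

\begin{Cor}
If $s\geq1$ and $B_S\geq0$, then all fibres of $\det\colon\Quot\to\Pic$ are nonempty and connected. In particular, $\Quot$ is connected.
\end{Cor}

\begin{proof}
By Theorem~\ref{T:main}(2) and base change, each derived fibre satisfies $H^0(\CO)=\CC$. So it is nonempty. A splitting into two nonempty open and closed parts would give a nontrivial idempotent in this ring.
\end{proof}

The second one lifts all three cases of the vanishing of Euler characteristics in \cite[Theorem 1.6]{SZ} to cohomology.

\begin{Cor}
Let $C=\PP^1$ and $V=\CO^n$, and let $\lambda$ be a nonempty partition. Then $H^\bullet(\Quot,\BS^\lambda\CS_x)=0$ in each of the following cases:
\begin{enumerate}
\item $\lambda_1\leq d+r$;
\item $\lambda_1\leq d+2r$ and $d\geq s$;
\item $\lambda_1\leq d+2r$, $d>0$ and $\lambda_s>0$.
\end{enumerate}
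\end{Cor}

\begin{proof}
In the first two cases $\lambda_1\leq B_S$, and Theorem~\ref{T:main}(3) applies. So assume that $0<d<s$ and $\lambda_s>0$. We work in case S, where now $\tau_0=1$. For $\tau\geq1$, formula \eqref{E:etaplus} gives $\eta^+_\kappa>j(d+2r)\geq j\lambda_1$. Hence the proof of Proposition~\ref{P:cross} goes through for $G=\BS^\lambda T_{\CO_x}$.

By Lemma~\ref{L:zero}, the cohomology in question is that of $G$ on $\fM'^{\,+}_0$, for the type $(s-d,0)$. There $\ul E'$ is a vector bundle of rank $s-d<s$, so $G$ is zero.
\end{proof}

\section{Hyperquot schemes}\label{S:flags}

\subsection{The derived structure}
Consider the derived stack of chains of morphisms $S_1\to\dots\to S_l\to V$ of coherent sheaves of given ranks and degrees. The derived scheme $\HQuot$ is its open part where all the morphisms are injective. We put $S_0=0$ and $S_{l+1}=V$, so that $s_0=0$, $s_{l+1}=n$ and $\delta_0=\delta_{l+1}=0$.

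Forgetting $S_i$ gives a proper map $\varpi\colon\HQuot\to\HQuot'$ to a hyperquot scheme of flags with $l-1$ members. Its derived fibre over a closed point is the derived Quot scheme of the subsheaves
$$
\overline S=S_i/S_{i-1}\ \subset\ \overline V=S_{i+1}/S_{i-1}.
$$
Indeed, taking cones identifies the factorizations $S_{i-1}\to S_i\to S_{i+1}$ with the morphisms $\overline S\to\overline V$. The inverse construction is the fibre product, and both work in derived families. The sheaf $\overline V$ may have torsion, which Theorem~\ref{T:main} allows.

\begin{Lem}\label{L:corner}
Under the assumption of Theorem~\ref{T:flags}, there is an index $i$ such that the fibres of $\varpi$ satisfy $B_S\geq N$.
\end{Lem}

\begin{proof}
Choose $i$ so that $c=\delta_i/\big(s_i(n-s_i)\big)$ is maximal. Then $c\geq g+N/2$. We have
$$
\mu(\overline V)-\mu(\overline S)=\frac{\delta_i-\delta_{i-1}}{s_i-s_{i-1}}-\frac{\delta_{i+1}-\delta_{i-1}}{s_{i+1}-s_{i-1}} .
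$$
The right hand side is a decreasing function of $\delta_{i-1}$ and of $\delta_{i+1}$. Substituting the upper bounds $\delta_{i\pm1}\leq c\,s_{i\pm1}(n-s_{i\pm1})$, we find
$$
\mu(\overline V)-\mu(\overline S)\geq c(s_{i+1}-s_i)\geq g+N/2 .
$$
Since $\lfloor t\rfloor+1\geq t$, the definition of $B_S$ gives
$$
B_S\geq\rk\overline V\cdot\big(\mu(\overline V)-\mu(\overline S)-g\big).
$$
As $\rk\overline V\geq2$, this is at least $N$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:flags}}
Let $G$ be a product of $p\leq N$ complexes of the form $\CS_{h,A}$, where $1\leq h\leq l$. By the argument of Section~\ref{SS:proof}, it is enough to prove that $\Rdet G=0$ for $p\geq1$, and that $\Rdet\CO=\CO$. We use induction on $l$. For $l=0$ the hyperquot scheme is a point, and there is nothing to prove.

Choose $i$ as in Lemma~\ref{L:corner}, and consider the proper map
$$
\psi=(\varpi,\det S_i)\colon\HQuot\to\HQuot'\times\Pic .
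$$
Let $\overline\CS_A$ be the tautological complex of $S_i/S_{i-1}$. We claim that $\CO\to R\psi_*\CO$ is an isomorphism, and that $R\psi_*$ kills every product of at least one and at most $N$ complexes $\overline\CS_A$. These direct images are bounded above and have coherent cohomology. By Nakayama's lemma and base change, the claim can be checked over each closed point of $\HQuot'$. There $\det S_i$ differs from $\det\overline S$ by a translation, so the claim follows from Theorem~\ref{T:main}.

Let $G'$ be obtained from $G$ by replacing each factor $\CS_{i,A}$ by $\CS_{i-1,A}$. It is a complex on $\HQuot'$. The exact triangles
$$
\CS_{i-1,A}\to\CS_{i,A}\to\overline\CS_A
$$
give a map $\varpi^*G'\to G$. Its cone is an iterated extension of products of a pull-back from $\HQuot'$ with at least one and at most $N$ complexes $\overline\CS_A$. By the claim and the projection formula,
$$
R\psi_*G=G'\boxtimes\CO_{\Pic}.
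$$
The complex $G'$ is either zero (if a factor $\CS_{0,A}$ occurs) or a product of $p$ complexes of the same form on $\HQuot'$. The remaining numbers $\delta_h$ satisfy the same inequalities as before. So the induction hypothesis applies to $G'$, and the theorem follows. \qed

\end{document}
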